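\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[lemma]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\Fr}{Fr\'echet}
\newcommand{\first}{\mathrm{first}}
\newcommand{\last}{\mathrm{last}}
\newcommand{\rk}{\mathrm{rank}}
\newcommand{\NW}{\mathrm{NW}}
\newcommand{\NE}{\mathrm{NE}}
\newcommand{\SW}{\mathrm{SW}}
\newcommand{\SE}{\mathrm{SE}}
\newcommand{\In}{\mathrm{In}}
\newcommand{\Out}{\mathrm{Out}}

\title{Tight Bounds for Matching Polygonal Chains Under Translation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the \Fr\ distance under translation between two polygonal chains with $n$ edges. The paper has two parts. In the first, we give a deterministic algorithm that solves the decision problem in the plane in time $O(n^6\log^4 n)$, and computes the distance in time $O(n^6\log^6 n)$. The original algorithm of Efrat, Indyk and Venkatasubramanian takes time $\tilde O(n^{10})$, and the best previous bound was $\tilde O(n^{7+1/3})$. For the discrete \Fr\ distance, the same method lowers the bound from $\tilde O(n^{4+2/3})$ to $\tilde O(n^4)$, which matches a known conditional lower bound.

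In the second part, we show that the continuous problem has no $O(n^{6-\varepsilon})$ algorithm unless the Strong Exponential Time Hypothesis fails. Both parts extend to every fixed dimension $d\ge2$. Under this hypothesis, the optimal exponent is $3d$ for the continuous distance and $2d$ for the discrete distance.
\end{abstract}

\section{Introduction}

The \Fr\ distance compares two curves while respecting the order of their points. For curves $P,Q:[0,n]\to\R^d$ it is
\[ d_F(P,Q)=\inf_{\alpha,\beta}\ \max_{s\in[0,1]}\|P(\alpha(s))-Q(\beta(s))\|, \]
where $\alpha,\beta:[0,1]\to[0,n]$ are continuous, nondecreasing and onto, and the norm is Euclidean. Our curves are polygonal chains with vertices $P(0),\dots,P(n)$ and $Q(0),\dots,Q(n)$; a shorter chain is padded by repeating a vertex. For the \emph{discrete} \Fr\ distance one moves a pair of indices $(i,j)$ from $(0,0)$ to $(n,n)$, raising one or both by $1$ in each step, and minimizes the largest value of $\|P(i)-Q(j)\|$.

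In pattern matching the position of a chain is usually irrelevant, so one wants $\min_t d_F(P,Q+t)$. The \emph{decision problem} asks whether this minimum is at most a given $\delta$. We discuss algorithms and lower bounds for it in turn. The notation $\tilde O$ hides polylogarithmic factors.

\subsection{Matching under translation}

Efrat, Indyk and Venkatasubramanian~\cite{EIV} solved the planar decision problem in time $\tilde O(n^{10})$. Alt, Knauer and Wenk~\cite{AKW} obtained $\tilde O(n^8)$ by spending quadratic time at each vertex of an arrangement of $O(n^3)$ critical curves. Wenk~\cite{Wenk} extended this to $\tilde O(n^{3f+2})$ for transformations with $f$ degrees of freedom. These bounds stood until 2025, when Buchin, Buchin, Huang, Nusser and Wong~\cite{BBHNW} improved them to $\tilde O(n^{7+1/3})$ and $\tilde O(n^{3f+4/3})$.

For the discrete distance in the plane, Ben Avraham, Kaplan and Sharir~\cite{BKS} gave an $\tilde O(n^5)$ algorithm, which Bringmann, K\"unnemann and Nusser~\cite{BKN} improved to $\tilde O(n^{4+2/3})$. The algorithms of~\cite{BBHNW,BKS,BKN} walk through an arrangement while maintaining reachability in a planar digraph. Karczmarz and W\l odarczyk~\cite{KW} recently improved the update time for offline planar reachability. They note that a subpolynomial update time, which is not known, would give $n^{4+o(1)}$ for the discrete problem.

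\paragraph{Our Results}
In Section~\ref{sec:alg} we solve the decision problem in time $O(n^{3f}\log^4n)$ for the \Fr\ distance, and $O(n^{2f}\log^4 n)$ for the discrete distance, for any fixed semialgebraic family of affine maps with $f\ge2$ degrees of freedom. For translations in the plane these bounds are $O(n^6\log^4 n)$ and $O(n^4\log^4 n)$. Finding an optimal translation costs a further factor $O(\log^2n)$. We obtain no improvement for $f=1$.

The algorithm returns to an idea of~\cite{EIV}: cut the translation plane into pieces that meet few critical curves, and in each piece shrink the graph to the part that can change. We do this recursively, keeping the graph planar. Recursive shrinking is familiar from offline dynamic algorithms~\cite{Epp,CGHPS}. There it runs into the fact that a planar graph preserving reachability among $k$ vertices may need size $\Omega(k^2)$~\cite{GHP,KW}. Here that size is affordable, since an arrangement of $N$ curves splits into $O(N^2/k^2)$ pieces that meet $O(k)$ curves each.

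\subsection{Hardness}

Assume the Strong Exponential Time Hypothesis (SETH). Bringmann~\cite{Bri} showed that the \Fr\ distance of two fixed chains needs time $n^{2-o(1)}$, and the discrete distance under translation in the plane needs time $n^{4-o(1)}$~\cite{BKN}. The latter reduction depends on the traversal being restricted to vertices. Buchin et al.~\cite{BBHNW} asked for a nontrivial lower bound for the continuous problem, and named $n^6$ as the natural candidate.

\paragraph{Our Results}
In Section~\ref{sec:lb} we show that, for every fixed $d\ge2$ and $\varepsilon>0$, SETH rules out time $O(n^{3d-\varepsilon})$ for the \Fr\ distance under translation in $\R^d$, and time $O(n^{2d-\varepsilon})$ for the discrete distance. Thus our exponents for translations are optimal under SETH. The construction also shows, with no hypothesis, that the set of feasible translations can have $\Omega(n^{3d})$ connected components.

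\section{Computing The \Fr\ Distance Under Transformations}\label{sec:alg}

Fix $d$ and $f\ge2$. Let $\T$ be a semialgebraic set of affine maps of $\R^d$, of constant description complexity and dimension $f$. The main example is the translation plane. We must decide whether the \emph{feasible set} $\{t\in\T: d_F(P,t(Q))\le\delta\}$ is nonempty. This set is closed in $\T$, because the distance is continuous in $t$; the same holds for the discrete distance. As usual, we work on a real RAM on which operations on semialgebraic sets of constant complexity take constant time. We do not assume general position. The size $|G|$ of a graph is its number of vertices and edges, and parallel edges are allowed.

\paragraph{A grid with switches}
We first describe the feasible set by a single planar graph.

\begin{Def}
A \emph{network} over $\T$ consists of a planar directed acyclic graph (DAG) $G$, two vertices $s,s'$, and a collection of \emph{counters}. A counter $\kappa$ is a list of \emph{regions}, which are semialgebraic subsets of $\T$ of constant complexity. Its value $\kappa(t)$ is the number of its regions that contain $t$.

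Some edges of $G$ are \emph{switches}. Each has a label $(\kappa,r)$ with $r$ an integer, and no label is used twice. The switch is \emph{on} at $t$ if $\kappa(t)\ge r$, and \emph{off} otherwise. The network \emph{accepts} $t$ if some path from $s$ to $s'$ uses no switch that is off. It has \emph{order} $N$ if the lists have total length at most $N$ and $|G|\le N^2$. Different list entries count as different regions.
\end{Def}

The graph in the next lemma is a variant of the grid of Buchin et al.~\cite{BBHNW}.

\begin{lemma}\label{lem:net}
In time $O(n^4)$ one can build a network of order $O(n^3)$ that accepts exactly the feasible set. For the discrete distance, order $O(n^2)$ suffices.
\end{lemma}

\begin{proof}
Assume $n\ge2$. The \emph{free space} consists of the points $(x,y)\in[0,n]^2$ with $\|P(x)-t(Q(y))\|\le\delta$. Alt and Godau~\cite{AG} showed that it is convex in each unit cell, and that $t$ is feasible if and only if it contains a monotone path from $(0,0)$ to $(n,n)$. For $1\le i<n$ and $0\le j<n$, let
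\[ I_{ij}=\{\lambda\in[0,1]: (i,j+\lambda)\text{ is free}\}. \]
Write $I_{ij}=[a_{ij},b_{ij}]$ if it is nonempty, and set $a_{ij}=b_{ij}=0$ otherwise.

By convexity, $t$ is feasible if and only if $(0,0)$ and $(n,n)$ are free and there is a staircase of cells from the first cell to the last, with a free point on each side crossed, such that these points form a monotone sequence. (A path through a corner crosses two sides at that corner.) Where the staircase turns, monotonicity is automatic. For a maximal run of steps to the right in row $j$, crossing the lines $x=i,\dots,k$, suitable points exist if and only if
\begin{equation}\label{eq:run}
I_{ij},\dots,I_{kj}\text{ are nonempty, and } a_{lj}\le b_{mj}\text{ for all } i\le l\le m\le k.
\end{equation}
Runs of upward steps are symmetric.

Let $w=2(n-1)$. In each row $j$, rank the $w$ values $a_{ij},b_{ij}$ from $1$ to $w$. Break ties by putting $a$'s before $b$'s, and then by index. Thus $a_{lj}\le b_{mj}$ if and only if $\rk(a_{lj})\le\rk(b_{mj})$.

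Take the $nw\times nw$ grid with edges directed right and up, and assign one $w\times w$ block to each cell. In row $j$, exactly $w$ edges cross the line $x=i$. Replace the $r$th lowest by three switches in series, which test
\[ I_{ij}\ne\emptyset,\qquad \rk(a_{ij})\le r,\qquad \rk(b_{ij})\ge r. \]
Treat columns in the same way. Join $s$ to the lower left vertex, and the upper right vertex to $s'$, by switches testing that $(0,0)$ and $(n,n)$ are free.

A path from $s$ to $s'$ also follows a staircase. In a block where it turns, every entry reaches every exit. Along a run to the right, it needs the intervals to be nonempty, and it must choose a nondecreasing sequence of integers from the intervals $[\rk(a_{lj}),\rk(b_{lj})]$. This is possible exactly when~\eqref{eq:run} holds. So the network accepts the feasible set.

Each of the $O(n^3)$ tests of nonemptiness or freeness gets its own counter, with one region. For each $a_{ij}$, one counter counts the values ranked after it in its row, and the test $\rk(a_{ij})\le r$ has threshold $w-r$. For each $b_{ij}$, one counter counts the values ranked before it, and the threshold is $r-1$. A comparison involves $O(1)$ vertices of the chains, so it defines a region of constant complexity. There are $O(n^3)$ regions, and $|G|=O(n^4)$.

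For the discrete distance, take the grid on $\{0,\dots,n\}^2$ with right, up and diagonal edges. Expand each vertex $(i,j)$ into a switch testing $\|P(i)-t(Q(j))\|\le\delta$. The incoming edges of a vertex are consecutive around it, so the graph stays planar.
\end{proof}

\paragraph{Shrinking a planar graph}
We use Thorup's decomposition~\cite{Tho} in the following form. Appendix~\ref{app:thorup} explains how his construction gives it. Components of a digraph are taken without regard to directions.

\begin{lemma}[Thorup]\label{lem:thorup}
Given a planar digraph $G$ of size $m$, one can build in time $O(m\log m)$ a rooted forest of depth $O(\log m)$, in which each node $\nu$ has a vertex set $V_\nu$ and a directed path $S_\nu$ in $G[V_\nu]$, with these properties.
\begin{enumerate}
\item[(i)] Each vertex lies in the sets of at most two roots. Each directed path lies in the set of some root, and it lies in every root set that contains both its ends.
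\item[(ii)] The sets of the children of $\nu$ are the components of $G[V_\nu]-S_\nu$.
\end{enumerate}
\end{lemma}

Goranci, Henzinger and Peng~\cite{GHP} used this decomposition to show that reachability among $k$ vertices of a planar digraph is preserved by a minor of size $O(k^2\log k)$. We follow their plan, including the count of branchings that goes back to Coppersmith and Elkin~\cite{CE}. What we add is a near-linear running time. To \emph{suppress} a vertex with one incoming and one outgoing edge is to replace it and these edges by one edge.

\begin{lemma}\label{lem:shrink}
Let $G$ be a planar DAG of size $m$ with $k$ designated terminals. In time $O(m\log m+k\log^2m)$ one can compute a graph of size $O(k^2\log^2m)$ with the same reachability relation on the terminals. It arises from $G$ by deleting edges and by deleting or suppressing non-terminals.
\end{lemma}

\begin{proof}
Order the outgoing edges of every vertex. If $x$ reaches $y$, the \emph{canonical path} from $x$ to $y$ always takes the first outgoing edge whose head reaches $y$. Subpaths of canonical paths are canonical. Since $G$ is acyclic, two canonical paths are therefore disjoint or meet in one common subpath.

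Build the forest of Lemma~\ref{lem:thorup}. For $u\in V_\nu$, let $\first_\nu(u)$ be the first vertex of $S_\nu$ that $u$ reaches in $G[V_\nu]$, and let $\last_\nu(u)$ be the last vertex of $S_\nu$ that reaches $u$ in $G[V_\nu]$. Either may be undefined. Searching from the vertices of $S_\nu$ in turn, without revisiting any vertex, gives these labels in time $O(|G[V_\nu]|)$. Some $x$--$y$ path in $G[V_\nu]$ meets $S_\nu$ if and only if
\begin{equation}\label{eq:catch}
\first_\nu(x)\text{ and }\last_\nu(y)\text{ exist, and }\first_\nu(x)\le\last_\nu(y)\text{ along }S_\nu.
\end{equation}

Suppose $x,y\in V_\nu$ and $x$ reaches $y$. Call $(x,y)$ \emph{confined} to $\nu$ if all $x$--$y$ paths of $G$ lie in $V_\nu$. By (i), (ii) and induction from the root, this holds if and only if~\eqref{eq:catch} fails at every proper ancestor of $\nu$. So it can be tested in time $O(\log m)$.

The \emph{links} of $\nu$ are of three kinds:
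\begin{enumerate}
\item[(a)] the pairs $(u,\first_\nu(u))$, for terminals $u\in V_\nu$;
\item[(b)] the pairs $(\last_\nu(u),u)$, for terminals $u\in V_\nu$;
\item[(c)] the pairs that are consecutive along $S_\nu$ among the labels used in (a) and (b).
\end{enumerate}
There are $p=O(k\log m)$ links in all. Discard each link that is not confined to its node. Let $H$ consist of the terminals and the canonical paths of the remaining links.

\emph{Reachability.} Suppose terminal $u$ reaches terminal $v$. Let $\nu$ be a deepest node to which $(u,v)$ is confined; one exists by (i). Some $u$--$v$ path meets $S_\nu$, since otherwise the pair would be confined to a child. By~\eqref{eq:catch}, a chain of links of $\nu$ leads from $u$ to $v$. Any path between the ends of one of these links extends to a $u$--$v$ path, and so lies in $V_\nu$. Hence none of these links is discarded, and $u$ reaches $v$ in $H$.

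\emph{Size.} Consider one of the chosen paths. If a vertex on it has in-degree or out-degree at least $2$ in $H$, that vertex is an end of the subpath shared with some other chosen path. So the path has at most $2p$ such vertices, and at most $k$ terminals. Its other inner vertices can be suppressed. This leaves a graph of size $O(k+p(p+k))=O(k^2\log^2m)$.

\emph{Time.} A confined link has the same canonical path in $G$ and in $G[V_\nu]$. It suffices to mark the paths of the links of $\nu$ in time $O(|G[V_\nu]|)$.

For (a), the path leaves a vertex $z$ by the first edge whose head has the same label $\first_\nu$ as $z$. This edge depends only on $z$, so each walk can stop on meeting an earlier one.

For (b), run depth-first searches from the vertices of $S_\nu$, last to first, scanning outgoing edges in order and never revisiting a vertex. Then $u$ lies in the tree rooted at $\last_\nu(u)$. When the search takes an edge of the tree path to $u$, the heads of the earlier edges at that vertex are finished, by acyclicity. Everything they reach has been visited, so they do not reach $u$. Thus the tree path is canonical. We mark it backwards from $u$ until we meet an earlier path of this kind.

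For (c), a vertex $z$ reaches $y\in S_\nu$ if and only if $\first_\nu(z)\le y$, so we trace each path directly. These paths occupy ranges of a topological order that overlap only at their ends, so the total time is linear.
\end{proof}

\paragraph{Dividing the plane}
Consider now a network of order $N$ over $\R^2$. We need a hierarchy of pieces of the plane, each affected by few regions. The construction below is a combinatorial substitute for hierarchical cuttings~\cite{Cha}. It is based on levels, like Matou\v sek's planar cuttings~\cite{Mat}.

A vertical line meets a region in $O(1)$ intervals. We describe them by $O(1)$ \emph{markers}, each placed just below a real number, just above one, or at $\pm\infty$. A point of the line lies in the region if and only if an odd number of the region's markers are below it. Padding with markers at $+\infty$, we give every region the same number of markers on every line, numbered from bottom to top. There are $M=O(N)$ markers in total.

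Let $\pi(x)$ be their sorted order on the line with abscissa $x$, with ties broken by a fixed numbering. The set of $x$ at which one given marker precedes another is semialgebraic of constant complexity. So each pair changes order $O(1)$ times. Sort all these breakpoints. They split the $x$-axis into points and open intervals on which $\pi(x)$ is constant. We pass from each order to the next by repeatedly swapping an adjacent pair that has to change order. In time $O(N^2\log N)$ this gives a sequence of $X=O(N^2)$ adjacent swaps, whose successive orders $\pi_0,\dots,\pi_X$ include every $\pi(x)$. A swap is \emph{at $\ell$} if it exchanges ranks $\ell$ and $\ell+1$.

A \emph{position} is a pair $(\tau,\ell)$ with $0\le\tau\le X$ and $0\le\ell\le M$. We call $\tau$ its time, and the first $\ell$ markers of $\pi_\tau$ its \emph{prefix}. By the parity rule, the prefix assigns a value to each counter and a state to each switch. A point $(x,y)$ has the same switch states as the position with $\pi_\tau=\pi(x)$ whose prefix consists of the markers below $y$.

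Let $k_0$ be the least power of two that is at least $M$. For $k=1,2,4,\dots,k_0$, choose a residue class $\Lambda_k$ modulo $k$ as follows. Put $\Lambda_1=\mathbb Z$, and let $\Lambda_{2k}$ be whichever of the two classes inside $\Lambda_k$ has fewer swaps. Then at most $X/k$ swaps are at elements of $\Lambda_k$. A \emph{$k$-band} is a nonempty set $[\lambda,\lambda+k)\cap\{0,\dots,M\}$ with $\lambda\in\Lambda_k$. Its \emph{limits} are $\lambda$ and $\lambda+k$.

A \emph{box} of scale $k$ is the product of a time interval and a $k$-band. The boxes form a forest. Its roots are the at most two $k_0$-bands, taken over all times. To obtain the children of a box of scale $2k$, split its band into at most two $k$-bands. For each of them, cut the time interval at every $k$th swap that occurs at its limits. The boxes of each scale partition the positions. A marker is \emph{active} in a box with limits $\lambda,\lambda+k$ if its rank lies in $(\lambda,\lambda+k]$ at some time of the box.

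\begin{lemma}\label{lem:boxes}
There are $O(N^2/k^2)$ boxes of scale $k$, each with at most $2k$ active markers. A marker active in a box is active in its parent. An inactive marker belongs to the prefixes of all positions of the box, or of none.
\end{lemma}

\begin{proof}
Each swap is at a limit of at most two $k$-bands. So the number $n_k$ of boxes satisfies $n_k\le2n_{2k}+2X/k^2$, which gives $n_k\le2k_0/k+4X/k^2=O(N^2/k^2)$.

A root has at most $M\le k_0$ active markers. In any other box, at most $k$ markers have rank in $(\lambda,\lambda+k]$ at the start. Each of the fewer than $k$ swaps at the limits brings in at most one more. The second claim holds because time intervals and rank ranges are nested. For the third, a swap changes a rank by at most one, so the rank of an inactive marker stays at most $\lambda$ or stays above $\lambda+k$.
\end{proof}

We build the boxes by replaying the swaps once per scale, from $k_0$ downwards. For each box we record its active markers. We also record the rank, at its first time, of each marker active in its parent (of every marker, for a root). This takes time $O(N^2)$ per scale.

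\paragraph{The algorithm}
We can now evaluate a network at quadratically many points at once.

\begin{theorem}\label{thm:batch}
Given a network of order $N$ over $\R^2$ and $O(N^2)$ points, one can determine which of the points are accepted in time $O(N^2\log^4N)$.
\end{theorem}

\begin{proof}
Consider a box $\Delta$ of scale $k$. Call a region active if one of its markers is. Every other region has a fixed parity throughout $\Delta$. Suppose a counter $\kappa$ has $u$ active regions and $c$ inactive regions of odd parity. Its switches with $r\le c$ are on throughout $\Delta$, and those with $r>c+u$ are off. Call the others \emph{undecided}. Labels are distinct, so $\kappa$ has at most $u$ undecided switches, and $\Delta$ has at most $2k$.

On passing to a child, $c$ cannot decrease and $c+u$ cannot increase, so decided switches stay decided. Only markers active in the parent are involved in the change. Hence a depth-first traversal of the forest maintains all these data in time $O(k)$ per box, undoing the changes on return. At a root they are computed directly.

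For each box we construct a planar DAG $G_\Delta$, which contains $s$, $s'$ and the undecided switches. It satisfies the following invariant: at every position of $\Delta$, the vertex $s$ reaches $s'$ in $G_\Delta$ if and only if it does in $G$.

Start from the graph of the parent, or from $G$ at a root. Delete the switches now decided to be off, and make those decided to be on into ordinary edges. Set the undecided switches aside. Apply Lemma~\ref{lem:shrink}, with their endpoints and $s,s'$ as terminals, and then put them back. Their endpoints were neither deleted nor suppressed, so $G_\Delta$ arises from the starting graph by deletions and suppressions. It is therefore planar and acyclic. The undecided switches cut any $s$--$s'$ path into paths between terminals, so the invariant is preserved.

Every graph has size at most $N^2$, and thus $|G_\Delta|=O(k^2\log^2N)$. A root costs $O(N^2\log N)$. The parent of any other box has scale $2k$, so that box costs $O(k^2\log^3N)$. By Lemma~\ref{lem:boxes}, each of the $O(\log N)$ scales costs $O(N^2\log^3N)$.

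Finally, we find the position of each given point by one binary search among the breakpoints and one in $\pi_\tau$. If we store the history of every rank, this takes time $O(\log^2N)$. Another binary search finds the box $\Delta$ of scale $1$ that contains the position. We set its $O(1)$ undecided switches according to the prefix and search $G_\Delta$, in time $O(\log^2N)$.
\end{proof}

It remains to choose the points. The same step reduces $f$ parameters to two.

\begin{theorem}\label{thm:main}
Given chains $P,Q$ with at most $n$ edges and $\delta\ge0$, one can find $t\in\T$ with $d_F(P,t(Q))\le\delta$, or report that none exists, in deterministic time $O(n^{3f}\log^4n)$. For the discrete distance the time is $O(n^{2f}\log^4n)$. In particular, for translations in the plane the bounds are $O(n^6\log^4n)$ and $O(n^4\log^4n)$.
\end{theorem}

\begin{proof}
Let $N$ be the order of the network of Lemma~\ref{lem:net}, and let $F$ be the feasible set. We use two standard facts~\cite{BPR}. First, cylindrical algebraic decomposition splits a semialgebraic set of constant complexity into $O(1)$ connected \emph{cells} of constant complexity, and a cell of dimension $e$ projects injectively onto some $e$ coordinates. Second, the relative boundary of a semialgebraic subset of a cell has smaller dimension than the cell.

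Let $\C_0$ be a decomposition of $\T$ into cells. For each $\sigma\in\C_i$ and each region $\gamma$, decompose the boundary of $\gamma\cap\sigma$ relative to $\sigma$. Put the resulting cells into $\C_{i+1}$, as children of $\sigma$. Then $\C_i$ consists of $O(N^i)$ cells of dimension at most $f-i$, and $\C_{f+1}$ is empty. Choose one sample point in every cell.

Suppose $F\ne\emptyset$. Take the largest $i$ for which some $\sigma\in\C_i$ meets $F$. We claim that $\sigma\subseteq F$. Otherwise, since $\sigma$ is connected and $F$ is closed in $\T$, some point of $F\cap\sigma$ is a limit of points of $\sigma\setminus F$. Acceptance depends only on membership in the regions, so this point lies on the relative boundary of some $\gamma\cap\sigma$. It thus lies in a cell of $\C_{i+1}$, a contradiction. Hence $F$ contains a sample point.

We test the samples of $\C_i$ with $i<f-2$ one at a time, in time $O(N^2)$ each. We group the others by their ancestor $\sigma\in\C_{f-2}$. There are $O(N^{f-2})$ groups of $O(N^2)$ points. For each group, project $\sigma$ injectively into $\R^2$, together with the samples and the sets $\gamma\cap\sigma$, and apply Theorem~\ref{thm:batch}. The total time is $O(N^f\log^4N)$.
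\end{proof}

\paragraph{Finding the optimum}
As in~\cite{AKW}, we pass from decision to optimization by parametric search~\cite{Meg}.

\begin{cor}
For fixed $d\ge2$, the value $\delta^*=\min_{t\in\R^d}d_F(P,Q+t)$ and an optimal translation can be computed in time $O(n^{3d}\log^6n)$. For the discrete distance the time is $O(n^{2d}\log^6n)$.
\end{cor}

\begin{proof}
The decision algorithm consults $\delta$ only when it constructs cells, samples, markers and breakpoints, when it sorts the breakpoints, and when it finds the positions of the samples. Each such test is a semialgebraic predicate of constant complexity in $\delta$ and $O(1)$ vertices. With a sorting network of logarithmic depth~\cite{AKS}, the tests form $O(\log n)$ rounds of $O(N^d)$ independent tests.

After checking $\delta=0$, we maintain an interval $(\delta_1,\delta_2]$ containing $\delta^*$. In each round, compute the $O(1)$ values of $\delta$ at which each test changes its outcome. A binary search among them, with $O(\log n)$ calls to Theorem~\ref{thm:main}, shrinks the interval until every test of the round is constant on $(\delta_1,\delta_2)$. In the end, the decision algorithm gives one answer on all of $(\delta_1,\delta_2)$. That answer is no, since $\delta_1<\delta^*$. So $\delta^*=\delta_2$, and one more call finds a translation.
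\end{proof}

\section{A Matching Lower Bound}\label{sec:lb}

In the \emph{$k$-Orthogonal Vectors} problem ($k$-OV) we are given $k$ lists of $h$ vectors in $\{0,1\}^D$. We must choose one vector from each list so that, in every coordinate, some chosen vector is $0$. For fixed $k\ge2$ and $\varepsilon>0$, SETH rules out time $h^{k-\varepsilon}D^{O(1)}$~\cite{Wil,VW}.

Fix $d\ge2$. We reduce from $3d$-OV. As in~\cite{BKN}, the digits of the translation encode the chosen vectors, and the chains evaluate an AND of ORs. The main new ingredient is a gadget of linear size that reads three digits from one coordinate, rather than two.

We work with ordered stabbing, in the sense of~\cite{GHMS}. A curve $R$ \emph{visits} a sequence of sets $\Pi=H_1\cdots H_m$ if there are parameters $s_1\le\dots\le s_m$ with $R(s_i)\in H_i$. Otherwise $\Pi$ \emph{blocks} $R$. Juxtaposition denotes concatenation, both of sequences and of curves.

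\begin{lemma}\label{lem:block}
If $\Pi_1$ blocks $R_1$ and $\Pi_2$ blocks $R_2$, then every sequence that has $\Pi_1\Pi_2$ as a subsequence blocks $R_1R_2$.
\end{lemma}

\begin{proof}
In a visit of $\Pi_1\Pi_2$, either all of $\Pi_1$ is visited on $R_1$, or all of $\Pi_2$ is visited on $R_2$.
\end{proof}

Our sets are halfspaces given by explicit inequalities. We write $H^+$ for $H$ with its inequality relaxed by $1$, and $\Pi^+$ for the sequence of relaxed halfspaces. Assume $h\ge2$, and put
\[ [h]=\{0,\dots,h-1\},\qquad K=3h^3,\qquad W=10dK. \]

\subsection{Reading three digits}

Let $A\subseteq3h^2[h]$, $B\subseteq3h[h]$ and $C\subseteq3[h]$ be nonempty. The gadget for $(A,B,C)$ is a curve $R$ and a sequence $\Pi$ in a plane with coordinates $(u,v)$.

The curve $R$ runs from the origin to $(0,-2W)$. For each $a\in A$, in increasing order, it makes two clockwise laps around the rectangle $[-W-a,W-a]\times[-2W,2W]$, starting and ending at $(0,-2W)$. It then returns to the origin.

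The sequence uses the halfplanes
\begin{align*}
\NW(s)&:\ v-u\le W-2s, & \NE(s)&:\ v+u\le W+2s,\\
\SW(s)&:\ -v-u\le W-2s, & \SE(s)&:\ -v+u\le W+2s,\\
\In&:\ u\le-W+3h^2-3, & \Out&:\ u\ge W+\min B.
\end{align*}
Each of the first four cuts off the corner of the rectangle that its name indicates. Write $B=\{b_1<\dots<b_\beta\}$ and $C=\{c_1<\dots<c_\gamma\}$. Add the sentinels $b_0=c_0=-2K$ and $b_{\beta+1}=c_{\gamma+1}=2K$. Let $\Pi_B$ list the pairs $\NW(b_{k+1})\,\NE(b_k)$ for $k=0,\dots,\beta$. Let $\Pi_C$ list the pairs $\SE(c_i)\,\SW(c_{i+1})$ in the decreasing order $i=\gamma,\dots,0$. Finally, let
\[ \Pi=\In\ \ \SW(0)\ \ \Pi_B\ \ \Pi_C\ \ \Pi_B\ \ \SE(3h-3)\ \ \Out. \]
Both $R$ and $\Pi$ have size $O(h)$.

\begin{lemma}\label{lem:gadget}
Let $x,y\in[-1,K+1]$.
\begin{enumerate}
\item[(a)] If $x\in A+B+C$, then $R+(x,y)$ visits $\Pi$, and it does so during its laps.
\item[(b)] If $x$ has distance more than $1$ from $A+B+C$, then $\Pi^+$ blocks $R+(x,y)$.
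\end{enumerate}
\end{lemma}

\begin{proof}
For $a\in A$, put $z=x-a$. The translated rectangle of $a$ has its vertical sides at $u=\pm W+z$. For all $b,c\in[-2K,2K]$, these sides contain the points
\[ p(b,c)=(-W+z,\ c-b),\qquad q(b,c)=(W+z,\ b-c). \]

(a) Let $x=a+b_k+c_i$, and put $p=p(b_k,c_i)$ and $q=q(b_k,c_i)$. The point $p$ lies in $\In$, in $\NW(s)$ for $s\le b_k$, in $\SW(s)$ for $s\le c_i$, and in every $\NE$ and $\SE$ halfplane of $\Pi$. The point $q$ lies in $\Out$, in $\NE(s)$ for $s\ge b_k$, in $\SE(s)$ for $s\ge c_i$, and in every $\NW$ and $\SW$ halfplane of $\Pi$.

The two laps of $a$ pass through $p,q,p,q$ in this order. Start at $p$. In each copy of $\Pi_B$, move to $q$ just before the pair with index $k$. In $\Pi_C$, move to $p$ just after the pair with index $i$. This visits $\Pi$.

(b) If $x-a<b_1-1$ for all $a\in A$, then $\Out^+$ misses the whole curve. Otherwise take the largest $a$ with $z=x-a\ge b_1-1$. Then $\Out^+$ misses the part of the curve after the laps of $a$. Every smaller $a'\in A$ has $x-a'\ge3h^2-1$, so $\In^+$ misses the part before them. It remains to block the two laps.

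Substitution shows that
\begin{align*}
z<b+c-1&\ \Longrightarrow\ p(b,c)\notin\SW(c)^+\cup\NW(b)^+,\\
z>b+c+1&\ \Longrightarrow\ q(b,c)\notin\NE(b)^+\cup\SE(c)^+.
\end{align*}
Split each lap at $(x,y+2W)$ into a left half and a right half. In the first case, cut a left half at $p(b,c)$ into two L-shaped pieces. We claim that $\SW(c)^+$ misses the lower piece and $\NW(b)^+$ misses the upper piece. On the vertical part of a piece, the left-hand side of its inequality grows as we move away from $p(b,c)$. On the horizontal part, it is at least $2W-2K-2>W+4K+1$. This proves the claim, so $\SW(c)^+\NW(b)^+$ blocks the left half. In the same way, in the second case $\NE(b)^+\SE(c)^+$ blocks a right half.

Choose $k\in\{1,\dots,\beta\}$ with $b_k-1\le z<b_{k+1}-1$. The number $z-b_k$ has distance more than $1$ from $C$, so there is $i\in\{0,\dots,\gamma\}$ with $c_i+1<z-b_k<c_{i+1}-1$. Since also $b_k-b_{k-1}\ge3h$, we have
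\[ z<b_{k+1}-1,\qquad z>b_k+c_i+1,\qquad z<b_k+c_{i+1}-1,\qquad z>b_{k-1}+(3h-3)+1. \]
The four half laps are therefore blocked, in order, by the relaxations of
\[ \SW(0)\,\NW(b_{k+1}),\quad \NE(b_k)\,\SE(c_i),\quad \SW(c_{i+1})\,\NW(b_k),\quad \NE(b_{k-1})\,\SE(3h-3). \]
With $\In$ in front and $\Out$ behind, this is a subsequence of $\Pi$: it takes pair $k$ of the first $\Pi_B$, pair $i$ of $\Pi_C$, and pair $k-1$ of the second $\Pi_B$. Lemma~\ref{lem:block} completes the proof.
\end{proof}

\subsection{Combining the gadgets}

To place a gadget \emph{on coordinate $j$} of $\R^d$, identify $u$ with $x_j$ and $v$ with any other coordinate. The halfplanes become halfspaces. A translation $t$ \emph{satisfies} the gadget if $t_j\in A+B+C$, and \emph{nearly satisfies} it if $t_j$ is within distance $1$ of this set. A \emph{clause} is a nonempty list of at most $3d$ gadgets. It is (nearly) satisfied if one of its gadgets is.

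\begin{lemma}\label{lem:formula}
Given $D\ge1$ clauses, one can construct in linear time a chain $Q$ and a sequence $\Omega$ of halfspaces, both of size $O(hD)$, with these properties.
\begin{enumerate}
\item[(a)] If $t\in[0,K]^d$ satisfies all clauses, then $Q+t$ visits $\Omega$.
\item[(b)] If $Q+t$ visits $\Omega^+$, then $t$ nearly satisfies all clauses.
\end{enumerate}
\end{lemma}

\begin{proof}
A \emph{spike} to a point runs from the origin to that point and back. Let $e_1,\dots,e_d$ be the unit vectors, and let $\zeta$ and $\eta$ be the spikes to $3We_1$ and $4We_1$. Define
\[ Z:\ x_1\ge3W,\qquad Y:\ x_1\ge4W,\qquad S:\ x_1+\dots+x_d\le-W. \]
Let $U$ run through the $2d$ spikes to $\pm2We_j$, and repeat this round $L+2$ times, where $L=O(h)$ is the largest length of a gadget sequence. For a clause with gadgets $(R_1,\Pi_1),\dots,(R_g,\Pi_g)$, put
\[ \Gamma=R_1\,(\zeta U\zeta)\,R_2\cdots(\zeta U\zeta)\,R_g,\qquad
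\Sigma=\Pi_1\,(SZS)\,\Pi_2\cdots(SZS)\,\Pi_g. \]
Write $\Gamma_l,\Sigma_l$ for those of clause $l$. Let $\Gamma_0$ consist of the spikes to $4We_j$ for $j\ge2$ and to $-4We_j$ for all $j$. Let $\Sigma_0$ list, in the same order, the halfspaces $x_j\ge4W$ for $j\ge2$ and $x_j\le-4W+K$ for all $j$. Set
\[ Q=\Gamma_0\,(\eta\,\Gamma_1)\cdots(\eta\,\Gamma_D),\qquad
\Omega=\Sigma_0\,(YS\Sigma_1S)\cdots(YS\Sigma_DS). \]
In the rest of the proof, all pieces of $Q$ are understood to be translated by $t$.

(a) The curve $\Gamma_0$ visits $\Sigma_0$, the spike $\eta$ meets $Y$, and $\zeta$ meets $Z$. Each round of $U$ meets $S$ and every gadget halfspace, so $U$ visits every $S\Pi_rS$.

Suppose gadget $r_0$ of a clause is satisfied. The curve $R_{r_0}$ is in $S$ just before and just after its laps. By Lemma~\ref{lem:gadget}(a) it visits $S\Pi_{r_0}S$. For $r<r_0$, visit $S\Pi_rSZ$ on the piece $U\zeta$ between $R_r$ and $R_{r+1}$. For $r>r_0$, visit $ZS\Pi_rS$ on the piece $\zeta U$ between $R_{r-1}$ and $R_r$. Thus $\Gamma$ visits $S\Sigma S$, and $Q+t$ visits $\Omega$.

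(b) The untranslated chain $Q$ lies in $[-4W,4W]^d$. So visiting $\Sigma_0^+$ and $Y^+$ forces $t\in[-1,K+1]^d$. For such $t$, the set $S^+$ misses $\zeta$ and $\eta$, the set $Z^+$ misses $U$, and $Y^+$ misses $\Gamma_0,\dots,\Gamma_D$.

Suppose clause $l$ is not nearly satisfied. For each of its gadgets, $\Pi_r^+$ blocks $R_r$ by Lemma~\ref{lem:gadget}(b). Also $(SZS)^+$ blocks $\zeta U\zeta$. By Lemma~\ref{lem:block}, $\Sigma_l^+$ blocks $\Gamma_l$. The relaxation of $(YS)^l$ blocks the part of the chain before $\Gamma_l$, and the relaxation of $(SY)^{D-l}$ blocks the part after it. Since $(YS)^l\,\Sigma_l\,(SY)^{D-l}$ is a subsequence of $\Omega$, the sequence $\Omega^+$ blocks $Q+t$, a contradiction.
\end{proof}

Next we turn the halfspaces into a chain.

\begin{lemma}\label{lem:balls}
For $Q$ and $\Omega$ as above, one can construct a number $\delta$ and a chain $P$ of size $O(hD)$ with these properties. If $t\in[0,K]^d$ and $Q+t$ visits $\Omega$, then $d_F(P,Q+t)\le\delta$. For any $t$, if $d_F(P,Q+t)\le\delta$, then $Q+t$ visits $\Omega^+$. The number $\delta$ and all coordinates are multiples of $1/(4d^2)$ of absolute value $O(h^6)$.
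\end{lemma}

\begin{proof}
Put $\rho=5dW$, $\mu=1/(2d)$ and $\delta=2\rho^2/\mu$. For $t\in[0,K]^d$, the chain $Q+t$ lies within distance $\rho$ of the origin $o$.

Write a halfspace $H$ of $\Omega$ as $\langle\nu,x\rangle\le\theta$, with $\|\nu\|=1$. Then $|\theta|\le\rho$. The original normal has length at most $\sqrt d$, so $H^+$ contains the halfspace $\langle\nu,x\rangle\le\theta+2\mu$. Let $p'=(\theta+\mu-\delta)\nu$. If $x\in H$ and $\|x\|\le\rho$, the component of $x-p'$ along $\nu$ lies in $[0,\delta-\mu]$, and the orthogonal component has length at most $\rho$. Hence
\[ \|x-p'\|\le\delta-\mu+\rho^2/\delta=\delta-\mu/2. \]
Round $p'$ to a point $p_H$ of the grid of spacing $1/(4d^2)$, moving it by at most $\mu/2$. The ball of radius $\delta$ about $p_H$ contains all these points $x$, and it is contained in $H^+$.

Let $P$ consist of the spikes to the points $p_H$, in the order of $\Omega$. If $d_F(P,Q+t)\le\delta$, then $Q+t$ visits the balls in order, and so it visits $\Omega^+$. Conversely, suppose $t\in[0,K]^d$ and $Q+t$ visits $\Omega$. Traverse $Q+t$ while $P$ waits at $o$. At the point where $H$ is visited, pause and traverse the spike to $p_H$. Both $o$ and $p_H$ are within $\delta$ of that point, and hence so is the whole spike.
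\end{proof}

\begin{theorem}\label{thm:lb}
Fix $d\ge2$ and $\varepsilon>0$. Unless SETH fails, no algorithm decides whether $\min_t d_F(P,Q+t)\le\delta$, for chains with $n$ edges in $\R^d$, in time $O(n^{3d-\varepsilon})$. This holds even when the input consists of integers with $O(\log n)$ bits.
\end{theorem}

\begin{proof}
Index the lists of a $3d$-OV instance by pairs $(j,r)$, with $1\le j\le d$ and $r\in\{0,1,2\}$. Index the vectors of each list by $[h]$. The choice of vector $i_{jr}$ from each list $(j,r)$ corresponds to the translation with
\[ t_j=3\,(i_{j0}+h\,i_{j1}+h^2i_{j2}). \]
For each of the $D$ coordinates of the vectors, form a clause with one gadget for each list $(j,r)$. This gadget is placed on coordinate $j$. Its $r$th digit is restricted to the indices of those vectors of the list that are $0$ in the given coordinate, and its other two digits are unrestricted. Omit the gadget if there is no such vector. If a clause becomes empty, the instance has no solution.

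Apply Lemmas~\ref{lem:formula} and~\ref{lem:balls}. A solution of the instance gives a translation in $[0,K]^d$ that satisfies all clauses, and this translation is feasible. Conversely, a feasible $t$ nearly satisfies all clauses. Round each $t_j$ to a nearest element of $3[h^3]$. An element within distance $1$ of $t_j$ is the unique nearest one, so the rounded translation satisfies all clauses. Its digits give a solution.

We have $n=O(hD)$, and scaling by $4d^2$ makes all numbers integers. An $O(n^{3d-\varepsilon})$ algorithm would thus solve $3d$-OV in time $h^{3d-\varepsilon'}D^{O(1)}$ for some $\varepsilon'>0$.
\end{proof}

\begin{cor}
For fixed $d\ge2$, the set $\{t\in\R^d:d_F(P,Q+t)\le\delta\}$ can have $\Omega(n^{3d})$ connected components.
\end{cor}

\begin{proof}
Take $d$ clauses, the $j$th consisting of one gadget on coordinate $j$ with no digit restricted. Then $n=O(h)$. The feasible set contains the $h^{3d}$ points of $(3[h^3])^d$. It lies in the union of the pairwise disjoint closed cubes of side $2$ centered at these points.
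\end{proof}

\subsection{The discrete distance}

A simpler gadget treats the discrete distance. The case $d=2$ of the next theorem is due to Bringmann, K\"unnemann and Nusser~\cite{BKN}.

\begin{theorem}
Fix $d\ge2$ and $\varepsilon>0$. Unless SETH fails, the decision problem for the discrete \Fr\ distance under translation in $\R^d$ cannot be solved in time $O(n^{2d-\varepsilon})$.
\end{theorem}

\begin{proof}
Regard each chain as its sequence of vertices, and allow visits only at vertices. Lemma~\ref{lem:block} still holds. In the gadget take $C=\{0\}$, and make only one lap for each $a\in A$. Let $\Pi$ consist of $\In$, then the pairs
\[ \{u\ge-W+b_{k+1}\}\ \ \{u\le W+b_k\}\qquad(k=0,\dots,\beta), \]
and then $\Out$.

If $x=a+b_k$, a left corner of the rectangle of $a$ visits $\In$ and the pairs with index less than $k$. A right corner visits the rest. If $x$ has distance more than $1$ from $A+B$, then either $\Out^+$ misses the whole curve, or we choose $a$ and $z$ as in Lemma~\ref{lem:gadget}(b). In the latter case $b_k+1<z<b_{k+1}-1$ for some $k$. The two relaxed halfplanes of pair $k$ miss the left and the right corners of the rectangle of $a$, respectively. Moreover $\In^+$ misses all earlier vertices, and $\Out^+$ misses all later ones. So Lemma~\ref{lem:gadget} holds for this gadget.

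All other visits in Lemmas~\ref{lem:formula} and~\ref{lem:balls} can be made at vertices, so both proofs apply to the discrete distance. The proof of Theorem~\ref{thm:lb}, with only the digits $r\in\{1,2\}$, now gives a reduction from $2d$-OV.
\end{proof}

\appendix
\section{Proof of Lemma~\ref{lem:thorup}}\label{app:thorup}

The construction is Thorup's~\cite[Section 2]{Tho}. It uses the following separator theorem~\cite{LT,Tho}. In a planar graph with a rooted spanning tree and nonnegative vertex weights, one can find in linear time three tree paths from the root whose removal leaves components of at most half the total weight.

Assume that $G$ is connected, and pick a vertex $r$. Let $L_0$ be the set of vertices reachable from $r$. For $i\ge1$, let $L_i$ consist of the remaining vertices that reach an earlier layer (for odd $i$) or are reachable from one (for even $i$). The union $L_0\cup\dots\cup L_i$ is closed under successors for even $i$, and under predecessors for odd $i$. So an edge between different layers leads from an odd layer to an adjacent even layer. A directed path therefore changes layer at most once, and lies in the layers of its two ends. Taking the components of the graphs $G[L_i\cup L_{i+1}]$ as root sets gives (i).

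The searches that compute the layers give a spanning tree $T$ rooted at $r$. Along a tree path from $r$ the layer index never decreases, and the part inside one layer is a directed path, in one direction or the other.

Fix a root set in $L_i\cup L_{i+1}$. We split it recursively, in rounds. A round receives a component $V$ of $G[L_0\cup\dots\cup L_{i+1}]-O$, where $O$ consists of the layers before $L_i$ and the paths chosen in the enclosing rounds. We maintain that $O$ is closed under taking parents in $T$. Then $O$ is connected or empty, and the parent of a vertex of $V$ lies in $V\cup O$.

Take $G[V]$ together with the tree edges from $V$ to $O$, and contract $O$ to one vertex of weight zero. (If $O$ is empty, then $r\in V$ and nothing is contracted.) The result is a minor of $G$, hence planar, and $T$ gives it a rooted spanning tree. Apply the separator theorem with unit weights on $V$. Adding the three paths to $O$ keeps it closed under parents.

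From each of the three paths, drop the part outside $V$ and the part shared with an earlier one, and split the rest by layer. This gives at most six disjoint directed paths. Remove them one at a time, each from the component that currently contains it, creating nodes as in (ii). A component containing none of the remaining paths has at most $|V|/2$ vertices, and it starts a new round. A round adds at most six levels and takes time $O(|G[V]|)$. The depth is thus $O(\log m)$, and the total time is $O(m\log m)$. \qed

\end{document}
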